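\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pg}{\mathbb{P}_g}
\newcommand{\Eg}{\mathbb{E}_g}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\Nb}{N_{\mathrm{bad}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\sinc}{sinc}

\title{Typical hyperbolic surfaces have a spectral gap greater than $1/4-g^{-1/3+\epsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Weil--Petersson random closed hyperbolic surface of genus $g$ has a spectral gap at least $1/4-g^{-1/3+\epsilon}$ with probability tending to one. The best previous bound was $1/4-O(g^{-c})$ for an unspecified $c>0$. We run the polynomial method to arbitrary order on the set of tangle-free surfaces, and use high moments to show that the terms of the resulting expansion vanish.
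\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Pg$ be the Weil--Petersson probability measure on the moduli space of closed hyperbolic surfaces of genus $g$, and let $0=\lambda_0<\lambda_1\leq\dots$ be the Laplace eigenvalues. Huber \cite{Huber} proved that $\lambda_1\leq 1/4+o(1)$ as $g\to\infty$, and Anantharaman and Monk \cite{AM1,AM2} proved that $\lambda_1\to1/4$ in probability. This article concerns the speed of that convergence.

\begin{thm}\label{thm:main}
For any $\epsilon>0$,
\[
\lim_{g\to\infty}\Pg\Big(\lambda_1\geq\frac14-g^{-\frac13+\epsilon}\Big)=1 .
\]
\end{thm}

The first uniform gap in this model is due to Mirzakhani \cite{Mir13}. It was raised to $3/16-\epsilon$ by Wu--Xue \cite{WX} and Lipnowski--Wright \cite{LW}, then to $2/9-\epsilon$ \cite{AM29} and $1/4-\epsilon$ \cite{AM2} by Anantharaman--Monk. The record so far is the bound $1/4-O(g^{-c})$ of Hide--Macera--Thomas \cite{HMT}, recently extended to surfaces with cusps \cite{cusps}, where $c>0$ is not specified. Theorem \ref{thm:main} allows every $c<1/3$. It does not reach the exponent $2/3$, which is conjectured to be optimal in \cite{HMT} by analogy with random regular graphs \cite{HMY}.

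Like \cite{HMT}, we use the polynomial method of Chen--Garza-Vargas--Tropp--van Handel \cite{CGTV}, in the approximate form of Magee--Puder--van Handel \cite{MPvH}. We expand the expected number of eigenvalues at distance at least $\delta$ below $1/4$ in powers of $1/g$. After $K$ terms, our remainder is about $\delta^{-3(K+1)}g^{-K}$. If these $K$ terms vanish, we obtain the exponent $K/(3K+3)$. The argument of \cite{HMT} corresponds to $K=1$, which gives $1/6$ with our remainder. The exponent $1/3$ requires all orders.

There are three steps. First, the power of $\delta$ above rests on an expansion of Weil--Petersson volumes with a remainder of size $(Cq/g)^q$ at order $q$, where \cite{HMT} has $(Cq)^{Cq}/g^q$. We prove it in Appendix \ref{app:vol}. Second, tangles make the second term non-zero. Following Friedman \cite{Fri} and \cite{LW,AM29,Moebius}, we remove them by inclusion-exclusion, and we show that this is compatible with the polynomial method (Sections \ref{sec:TF} to \ref{sec:poly}).

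The third step, which is the main new idea, is to show that the terms vanish by considering the $p$-th moment of the number of eigenvalues, for large $p$ (Sections \ref{sec:coeff} to \ref{sec:proof}). At length scale $L$, each of the $p$ geodesics in the trace formula brings an exponentially small factor. The subsurfaces which contribute at a given order have total volume at most $e^{C_0L}$, with $C_0$ independent of $p$. Hence the terms vanish for large $p$, and then for $p=1$ by positivity. In particular, we never need the Friedman--Ramanujan property of \cite{AM1,AM2} for non-simple geodesics. For classical random matrices, concentration of measure plays a similar role in \cite{CGvH}.

\section{Closed geodesics on tangle-free surfaces}\label{sec:TF}

Throughout, a \emph{geodesic} is a primitive unoriented closed geodesic, and a \emph{multi-curve} is a family of disjoint simple geodesics. We write $\chi(Y)$ for the absolute value of the Euler characteristic of $Y$, and $|\x|$ for the sum of the entries of a vector $\x$. The letter $C$ denotes a constant which may change from line to line.

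On a compact hyperbolic surface $Y$, closed or with geodesic boundary,
\begin{equation}\label{eq:count}
\#\{\gamma:\ell(\gamma)\leq \ell\}\leq C\chi(Y)e^{\ell}
\end{equation}
with $C$ universal. This follows from \cite[Theorem 4.1.6, Lemma 6.6.4]{Buser}, after doubling $Y$ if necessary. We shall need a better bound on small subsurfaces, and this is the purpose of the following hypothesis.

\begin{nota}
Let $0<\kappa<1\leq R$. A geodesic is \emph{bad} if its length is at most $\kappa$, or if it is non-simple and its length is at most $R$. We write $\Nb(X)$ for the number of bad geodesics of $X$, and $\TF$ for the event $\Nb=0$.
\end{nota}

\begin{rem}
This is a variant of the hypotheses of \cite{MT,LW,AM29}. Here $R$ does not grow with $g$.
\end{rem}

The systole is at most $\kappa$ with probability $O(\kappa^2)$ \cite[Theorem 4.2]{Mir13}. For fixed $R$, all geodesics of length at most $R$ are simple with probability tending to one \cite{MT}. This gives the next lemma.

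\begin{lem}\label{lem:probTF}
For small enough $\kappa$ and any $R$, we have $\limsup_{g}\Pg(X\notin\TF)\leq C\kappa^2$, with $C$ universal.
\end{lem}

The following bound is in the spirit of the counting lemmas of \cite[Section 2]{AM29} and \cite{Moebius}.

\begin{lem}\label{lem:few}
For any $K\geq1$ and $0<\kappa<1$, there exist $R=R(K,\kappa)$ and $C=C(K,\kappa)$ with the following property. Let $Y$ be a compact connected hyperbolic surface with non-empty geodesic boundary, with $\chi(Y)\leq K$ and no bad geodesic. Then, for all $\ell\geq0$,
\[
\#\{\gamma\subset Y:\ell(\gamma)\leq\ell\}\leq C\,(1+\ell(\partial Y))\,e^{\ell/2}.
\]
\end{lem}

\begin{proof}
Write $Y=G\backslash\tilde Y$, with $\tilde Y\subset\mathbb{H}^2$ closed and convex and $G$ a free group. Let $r\geq4$ be an integer and $R=8r$. Fix $x\in\tilde Y$.

Suppose that $a,b\in G$ move $x$ by at most $2r$ and do not commute. The convex core of $\langle a,b\rangle\backslash\mathbb{H}^2$ is a pair of pants or a once-holed torus, on which the homology class of a simple loop is zero or indivisible. The element $a^2b^2$ is not a proper power in $\langle a,b\rangle$ and has class $(2,2)$. Its axis therefore crosses one of its translates. This yields a non-simple geodesic of length at most $8r$ on $Y$, a contradiction.

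Hence the elements moving $x$ by at most $2r$ lie in a cyclic group, and there are at most $M:=1+4r/\kappa$ of them. Since $x$ is arbitrary, a ball of radius $r$ contains at most $M$ points of any orbit in $\tilde Y$. The convex set $\Omega:=B(x,r)\cap\tilde Y$ thus has area at most $2\pi KM$.

For each integer $1\leq s\leq r$, choose a maximal $1$-separated subset of $\partial B(x,s)\cap\tilde Y$. Two consecutive points of this subset subtend an angle at most $\pi/2$ at $x$, with at most three exceptions. They then span with $x$ an isosceles triangle in $\Omega$. Its half-base is at least $1/2$, and its height $h$ satisfies $\sinh h\geq\tanh(1/2)$, so its area is bounded below by a universal constant. These triangles have disjoint interiors, so the subset has $O(KM)$ points. By convexity, $\Omega$ is covered by $n_r=O(Kr^2/\kappa)$ balls of radius $2$ centred in $\tilde Y$.

Fix $r$ so large that $n_r\leq e^{(r-2)/2}$. By convexity and induction on $m$, the set $B(x,2+m(r-2))\cap\tilde Y$ is covered by $n_r^m$ such balls. Hence at most $Ce^{\ell/2}$ elements of $G$ move $x$ by at most $\ell+2$.

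Finally, $Y$ is covered by $C(1+\ell(\partial Y))$ balls of radius $1$. Indeed, this is clear for the points within distance $1/2$ of $\partial Y$, and the other points are centres of embedded discs of radius $\kappa/2$. A geodesic of length at most $\ell$ meeting one of these balls is represented by an element moving a fixed lift of its centre by at most $\ell+2$.
\end{proof}

\section{Inclusion-exclusion and integration over cores}\label{sec:cores}

If $\Nb\geq1$, then $\sum_{i\leq L}(-1)^i\binom{\Nb}{i}=(-1)^L\binom{\Nb-1}{L}$. Thus, for any integer $L\geq0$,
\begin{equation}\label{eq:bonf}
\Big|\one_{\TF}-\sum_{\#B\leq L}(-1)^{\#B}\Big|\leq\binom{\Nb}{L+1},
\end{equation}
where $B$ runs over sets of bad geodesics. We therefore need to average sums over families of geodesics. We do so by grouping the families according to the large piece of the surface which they avoid.

\subsection{The core of a family of geodesics}

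A connected union of geodesics of total length $\ell$, other than one simple geodesic, fills a subsurface $S$ with geodesic boundary. It is obtained by adding the complementary discs to a regular neighbourhood and tightening the boundary; see \cite{WX,AM1}. We have $\ell(\partial S)\leq2\ell$. The geodesics cut $S$ into discs and annuli, each of area at most its perimeter, so $2\pi\chi(S)\leq4\ell$.

For a finite family $\Gamma$ of geodesics, let $\partial\Gamma$ consist of the simple geodesics which are connected components of $\bigcup\Gamma$, and of the boundary curves of the surfaces filled by the other components. This is a multi-curve, and
\begin{equation}\label{eq:dGamma}
\ell(\partial\Gamma)\leq2\ell(\Gamma),\qquad \#\partial\Gamma\leq\#\Gamma+2\ell(\Gamma).
\end{equation}

\begin{nota}
A \emph{core} of $X$ is a set $Z=X\setminus X_0$, where $X_0$ is a component of the complement of a (possibly empty) multi-curve and $\chi(X_0)>g-1$. Its \emph{complexity} is $k=2g-2-\chi(X_0)$.

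The set $Z$ is the disjoint union of a possibly disconnected surface $Z^\circ$ with $\chi(Z^\circ)=k$, and of $c$ simple geodesics, which we call \emph{circles}. We denote by $x_1,\dots,x_{n'}$ the boundary lengths of $Z^\circ$, so that $n'\leq3k$, and by $y_1,\dots,y_c$ the lengths of the circles. Then $X_0$ has $n=n'+2c$ boundary components, of lengths
\[
\x=(x_1,\dots,x_{n'},y_1,y_1,\dots,y_c,y_c),
\]
and its genus is $h=g-(k+n)/2$.
\end{nota}

\begin{lem}\label{lem:core}
Let $\Gamma$ be a family of geodesics contained in a core $Z$.
\begin{enumerate}
\item There is a smallest core $Z(\Gamma)$ containing $\Gamma$. It equals $Z$ if and only if all circles and boundary curves of $Z$ belong to $\partial\Gamma$.
\item If $Z$ has complexity $k$ and no circles, then $Z(\Gamma)=Z(\Gamma')$ for a subfamily $\Gamma'$ with at most $(k+1)(3k+1)$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
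The surfaces filled by the components of $\bigcup\Gamma$ lie in $Z$. Hence $X_0$ lies in a component $X_1$ of $X\setminus\partial\Gamma$ which is disjoint from $\Gamma$. This is the only component with $\chi>g-1$, so it does not depend on $Z$, and $Z(\Gamma)=X\setminus X_1$. We have $X_0=X_1$ exactly when the frontier of $X_0$ lies in $\partial\Gamma$. This proves (1).

For (2), go through the elements of $\Gamma$, keeping those which are not contained in the core of the elements already kept. This gives a strictly increasing chain of cores inside $Z$. Two nested cores of equal complexity differ by circles, and a core inside $Z$ has at most $3k$ circles. The bound follows.
\end{proof}

Note that the criterion in (1) is intrinsic to $Z$ and can be checked on each component of $Z$ separately.

\subsection{Integration formula}

Let $V_{h,n}(\x)$ be the Weil--Petersson volumes, with the orbifold convention $V_{1,1}(x)=(x^2+4\pi^2)/48$. Set $V_{h,n}=V_{h,n}(0)$, $V_g=V_{g,0}$ and $\omega_m=(4\pi^2)^m\,\Gamma(m-\frac12)$. Then, with $C$ universal,
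\begin{equation}\label{eq:volbounds}
V_{h,n}(\x)\leq e^{|\x|/2}V_{h,n},\qquad V_{h,n}\leq C\omega_{2h-2+n},\qquad V_g\geq\omega_{2g-2}/C .
\end{equation}
The first bound is in \cite[Lemma 3.2]{Mir13}, as is the inequality $V_{h,n}\leq V_{h+1,n-2}$ for $n\geq4$. The latter reduces the other two bounds to the estimate $V_{h,n}\asymp\omega_{2h-2+n}$ for $n\leq3$, which follows from \cite[Theorem 1.2]{MZ}.

Let $H$ be a function of the isometry class of a core. Mirzakhani's integration formula \cite[Theorem 7.1]{Mir07}, in the form used in \cite{AM1} for functions of the metric on a subsurface, gives for $k<g-1$
\begin{equation}\label{eq:int}
\Eg\Big[\sum_{Z\text{ of complexity }k}H(Z)\Big]=\int H(Z)\,\frac{V_{h,n}(\x)}{V_g}\dd\mu_k(Z),
\end{equation}
where $V_{h,n}=0$ if $h<0$, and
\[
\mathrm{d}\mu_k=\frac1{n'!}\dd\mathrm{Vol}^{\mathrm{WP}}(Z^\circ)\prod_{i=1}^{n'}x_i\dd x_i\;\cdot\;\frac1{2^c\,c!}\prod_{i=1}^cy_i\dd y_i .
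\]
The integral includes a sum over $c$, over $n'$, and over the topological types of $Z^\circ$ with numbered boundary and no closed component. The measure $\mu_k$ does not depend on $g$.

\begin{lem}\label{lem:mass}
The set of cores with $c$ circles and $|\x|\leq\Lambda$ has $\mu_k$-measure at most $C^k\,k!\,e^{3\Lambda}/c!$, with $C$ universal.
\end{lem}

\begin{proof}
The type of $Z^\circ$ is determined by a partition of its boundary components and by the Euler characteristics of its components. There are at most $n'^{\,n'}\leq e^{n'}n'!$ choices for the former and $2^k$ for the latter. By \eqref{eq:volbounds}, the product of the volumes of the components is at most $C^kk!\,e^{\Lambda/2}$. We conclude using $n'\leq3k$ and $\int_{x_1+\dots+x_m\leq\Lambda}\prod x_i\dd x_i=\Lambda^{2m}/(2m)!\leq e^\Lambda$.
\end{proof}

The dependency of \eqref{eq:int} on $g$ is described by the following result, proved in Appendix \ref{app:vol}. Let $\cE_D$ be the span of the functions $x^i$ and $x^ie^{\pm x/2}$, for $0\leq i\leq D$.

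\begin{prp}\label{prp:vol}
There are a universal constant $C$ and, for all $k,n\geq0$ of the same parity, symmetric functions $v_r=v_r^{k,n}$ on $\R_{\geq0}^n$, $r\geq0$, with the following properties.
\begin{enumerate}
\item For $q\geq0$, $g\geq C(1+k+n+q)$ and $h=g-(k+n)/2$,
\[
\Big|\frac{V_{h,n}(\x)}{V_g}-\sum_{r<q}\frac{v_r(\x)}{g^{k+r}}\Big|\leq C^{1+k+n}e^{|\x|}\,\frac{(C(k+n+q))^q}{g^{k+q}} .
\]
In particular, $|v_q(\x)|\leq C^{1+k+n}e^{|\x|}(C(k+n+q))^q$.
\item For each $r$ there is $D_r$, independent of $k$ and $n$, such that $x_1\mapsto x_1v_r(\x)$ belongs to $\cE_{D_r}$ for all values of the other variables.
\end{enumerate}
\end{prp}

\section{Reduction to a polynomial in $1/g$}\label{sec:poly}

We now show that the moments of a sum over geodesics of length at most $L$, restricted to $\TF$, are close to polynomials in $1/g$ of degree $O(L)$. This holds as soon as $g$ is slightly larger than $L$. In this section we fix $\kappa$, $R$, an integer $p\geq1$ and $\eta\in(0,1)$, and constants may depend on them.

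\begin{nota}\label{nota:Q}
Let $L\geq R$ be an integer and $u$ a bounded measurable real function vanishing outside $(\kappa,L]$. We set $U(X)=\sum_\gamma u(\ell(\gamma))$. For a core $Z$, we set
\[
H(Z)=\sum(-1)^{\#B}\prod_{i=1}^pu(\ell(\gamma_i)),
\]
where the sum runs over the geodesics $\gamma_1,\dots,\gamma_p$ and the sets $B$ of at most $L$ bad geodesics such that $Z(\gamma_1,\dots,\gamma_p,B)=Z$. For an integer $N$, we define
\[
Q(z)=\sum_{k\leq N}\ \sum_{r<N}z^{k+r}\int H(Z)\,v_r^{k,n}(\x)\dd\mu_k(Z).
\]
\end{nota}

A core has at most $Cke^L+c$ geodesics of length at most $L$, and at most $Ck+c$ bad geodesics, by \eqref{eq:count}. Together with \eqref{eq:dGamma} and Lemma \ref{lem:core}, this shows that, for $|u|\leq1$,
\begin{equation}\label{eq:crude}
|H(Z)|\leq C^ke^{CL},\qquad H(Z)=0\ \text{ unless }\ c\leq L+p\ \text{ and }\ |\x|\leq CL.
\end{equation}

\begin{prp}\label{prp:poly}
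There is an integer $A$ such that, for $N=AL$, all large enough $L$ and all $g\geq L^{1+\eta}$,
\[
\big|\Eg[\one_{\TF}\,U^p]-Q(1/g)\big|\leq g^pe^{-L}\|u\|_\infty^p .
\]
\end{prp}

\begin{proof}
By homogeneity, we assume $\|u\|_\infty=1$. The constants $C$ below do not depend on $A$. For any fixed $A$ and $C$, we have $CN/g\leq g^{-\eta/3}$ once $L$ is large enough.

Consider the families made of at most $p$ geodesics of length at most $L$, and at most $L+1$ bad geodesics. By \eqref{eq:count}, there are at most $g^{CL}$ of them. For such a family $\Gamma$, the multi-curve $\partial\Gamma$ has length at most $CL$ and at most $CL$ components. The surfaces filled by $\Gamma$ have $\chi\leq CL<g-1$. So, if $X\setminus\partial\Gamma$ has a component with $\chi\geq2g-2-N$, this component avoids $\Gamma$, and $\Gamma$ has a core of complexity at most $N$.

By Lemma \ref{lem:rare}, the probability that this fails for some family is at most $g^{CL}(N/g)^N$. The expected number of families without such a core is therefore at most $g^{CL-\eta N/3}$. This is at most $g^{-L}$ if $A$ is large enough.

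We first bound the error in \eqref{eq:bonf}. If a set of $L+1$ bad geodesics has core $Z$, then $|\x|\leq CL$, $c\leq L+1$ and $Ck+c\geq L+1$. Each core contains at most $2^{Ck+c}$ such sets. By \eqref{eq:int}, Lemma \ref{lem:mass} and Proposition \ref{prp:vol} with $q=0$,
\[
\Eg\binom{\Nb}{L+1}\leq g^{-L}+e^{CL}\sum_{\substack{k\leq N,\ c\leq L+1\\ Ck+c\geq L+1}}\frac{(CN/g)^k}{c!}.
\]
In each term, $k\geq L/(2C)$ or $c\geq L/2$. The right-hand side is thus at most $L^{-\sigma L}$ for some $\sigma>0$ and all large $L$. Since $|U|\leq Cge^L$, we obtain from \eqref{eq:bonf} and \eqref{eq:int}
\[
\Big|\Eg[\one_{\TF}U^p]-\sum_{k\leq N}\int H(Z)\frac{V_{h,n}(\x)}{V_g}\dd\mu_k\Big|\leq(Cge^L)^pL^{-\sigma L}+g^{-L}.
\]

It remains to expand the volumes, using Proposition \ref{prp:vol} with $q=N$. This is allowed, because $k+n+N\leq CN$ on the support of $H$. The main terms add up to $Q(1/g)$. By \eqref{eq:crude} and Lemma \ref{lem:mass}, the remainders add up to at most
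\[
e^{CL}\sum_{k\leq N}(CN/g)^{k+N}\leq 2e^{CL}g^{-\eta N/3}\leq g^{-L}. \qedhere
\]
\end{proof}

\section{Estimate of the first coefficients}\label{sec:coeff}

The aim of this section is to bound the coefficients of $Q$ of order less than $K$. We fix $K$ and $\kappa$, and take $R=R(K,\kappa)$ from Lemma \ref{lem:few}. With $D_r$ as in Proposition \ref{prp:vol}, we let $D=\max_{r<K}D_r$. We assume that, for some $\theta\in(0,1]$,
\begin{equation}\label{eq:hypu}
|u(y)|\leq\theta\,ye^{-y/2},\qquad\Big|\int_\kappa^Lu(y)\,y^{i-1}e^{y}\dd y\Big|\leq\theta L^{i+1}\quad(0\leq i\leq2D).
\end{equation}

\begin{prp}\label{prp:coeff}
There is a constant $C_0$, depending only on $K$ and $\kappa$, with the following property. For any $p\geq1$ there is $C_p$ such that, for all large enough $L$, all $N\geq K$ and all $u$ satisfying \eqref{eq:hypu}, the coefficients of $1,z,\dots,z^{K-1}$ in $Q$ are bounded by
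\[
C_pL^{C_p}e^{C_0L}\,\theta^p+e^{-L}.
\]
\end{prp}

The essential point is that $C_0$ does not depend on $p$.

\subsection{Cores without circles}

For a core $Z$ without circles and $J\subseteq\{1,\dots,p\}$, let $H_J(Z)$ be the sum of $(-1)^{\#B}\prod_{i\in J}u(\ell(\gamma_i))$ over all $((\gamma_i)_{i\in J},B)$ with core $Z$. There is no restriction on $\#B$ here.

\begin{lem}\label{lem:HJ}
There is $C_1=C_1(K,\kappa)$ such that, if $Z$ has complexity less than $K$, then
\[
|H_J(Z)|\leq e^{C_1L}\,(C_1\theta L^3)^{\#J},
\]
and $H_J(Z)=0$ unless $\ell(\partial Z)\leq C_1L$.
\end{lem}

\begin{proof}
Here constants depend only on $K$ and $\kappa$. All geodesics involved have length at most $L$. By Lemma \ref{lem:core}(2), the core of any family of such geodesics in $Z$ is the core of at most $(K+1)(3K+1)$ of them. By \eqref{eq:dGamma} and \eqref{eq:count}, these cores have boundary length at most $CL$, and there are at most $e^{CL}$ of them. This proves the second claim.

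Fix $(\gamma_i)_{i\in J}$, and let $Z_1\subseteq Z$ be the core of this family. Suppose that $Z_1$ contains a bad geodesic $\beta$. Every core containing the $\gamma_i$ contains $\beta$. Adding $\beta$ to $B$, or removing it, therefore preserves the core of $((\gamma_i),B)$ and changes the sign. The sum over $B$ thus vanishes.

If $Z_1$ contains no bad geodesic, we bound the sum over $B$ by $2^{CK}$. Now $Z_1$ has at most $3K$ circles, and Lemma \ref{lem:few} applies to its other components. By \eqref{eq:hypu},
\[
\sum_{\gamma\subset Z_1}|u(\ell(\gamma))|\leq\theta\sum_{\gamma\subset Z_1,\ \ell(\gamma)\leq L}\ell(\gamma)e^{-\ell(\gamma)/2}\leq C\theta L^3 .
\]
We raise this to the power $\#J$ and sum over $Z_1$.
\end{proof}

\subsection{Contribution of the circles}

A circle carrying only one of the $\gamma_i$ is controlled by the second condition in \eqref{eq:hypu}. This is the cancellation found in \cite{AM1} for simple geodesics.

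\begin{proof}[Proof of Proposition \ref{prp:coeff}]
We must bound $\int Hv_r\dd\mu_k$ for $k+r<K$. Call a circle \emph{short} if its length is at most $\kappa$, and \emph{long} otherwise. Let $c'$ and $c''$ be the numbers of short and long circles. In a family contributing to $H(Z)$, each short circle belongs to $B$ and is none of the $\gamma_i$. Each long circle is one of the $\gamma_i$ and is not in $B$. In particular, $c''\leq p$.

By \eqref{eq:crude}, Lemma \ref{lem:mass} and the bound on $v_r$, the cores with $c'\geq L/2$ contribute at most $e^{C_pL}/\lceil L/2\rceil!$. This is at most $e^{-L}/K$ for large $L$.

If $c'<L/2$ and $L$ is large, then $Z$ has at most $L$ bad geodesics, so the condition $\#B\leq L$ is automatic. Let $y_1,\dots,y_{c''}$ be the lengths of the long circles. By Lemma \ref{lem:core}(1),
\begin{equation}\label{eq:factor}
H(Z)=(-1)^{c'}\sum_{J\subseteq\{1,\dots,p\}}H_J(Z^\circ)\sum_{\pi}\prod_{i\notin J}u(y_{\pi(i)}),
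\end{equation}
where $\pi$ runs over the surjections from the complement of $J$ onto $\{1,\dots,c''\}$.

Fix $J$, $\pi$, $Z^\circ$ and the lengths of the short circles. Consider $v_r$ as a function of the $2c''$ variables attached to the sides of the long circles, and multiply it by the product of these variables. By Proposition \ref{prp:vol}(2), the result lies in $\cE_D^{\otimes2c''}$. This space has dimension bounded in terms of $p$ and $K$. The coefficients in the product basis are therefore bounded by $C_p$ times the supremum on the unit cube. Since $n\leq3K+2p+2c'$, they are at most $C_pC^{c'}e^{\ell(\partial Z^\circ)}$.

For each basis element, the integral over the long circles, against $\prod y_j\dd y_j$, is a product of integrals
\[
\int_\kappa^Lu(y)^b\,y^{i-1}e^{my/2}\dd y,\qquad b\geq1,\quad 0\leq i\leq2D,\quad|m|\leq2,
\]
whose exponents $b$ add up to $p-\#J$. Each of these integrals is at most $\theta^bL^{b+i}$ in absolute value. This is the second condition in \eqref{eq:hypu} when $(b,m)=(1,2)$, and it follows from the first condition in all other cases.

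Integrating over the short circles and summing over $c'$ gives a factor at most $\sum_{c'}(C\kappa^2)^{c'}/c'!\leq C$. Finally, by Lemmas \ref{lem:HJ} and \ref{lem:mass},
\[
\int|H_J(Z^\circ)|\,e^{\ell(\partial Z^\circ)}\dd\mu_k(Z^\circ)\leq C e^{5C_1L}(C_1\theta L^3)^{\#J},
\]
the integral being over cores without circles. The number of choices of $(c'',J,\pi)$ depends only on $p$. The claim follows with $C_0=5C_1$.
\end{proof}

\section{Expansion of the smoothed eigenvalue count}\label{sec:smooth}

We now pass from geodesics to eigenvalues. The parameters $\kappa$, $R$, $p$, $\eta$ are fixed as in Section \ref{sec:poly}. Constants do not depend on the new parameter $\delta$ unless we say so.

\subsection{Test functions}

\begin{nota}
For $0<\delta\leq1/12$, let $f_\delta:\R\to[0,1]$ be a smooth even function such that:
\begin{itemize}
\item $f_\delta=1$ on $[\frac14+\delta,\frac12-\delta]$;
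\item $f_\delta(t)=0$ unless $\frac14+\frac\delta2\leq|t|\leq\frac12-\frac\delta2$;
\item $\int|f_\delta^{(m)}|\leq C_m\delta^{1-m}$ for all $m\geq1$.
\end{itemize}
We set $\cN_\delta(X)=\sum_jf_\delta(\sqrt{\lambda_j})$. For an even function $f$, we write $\|f\|_*=\sup_{t\geq0}(1+t)^4|f(t)|$ and
\[
\Theta(f)=\sum_jf(\sqrt{\lambda_j})-(g-1)\int_\R f\big(\sqrt{1/4+r^2}\big)\,r\tanh(\pi r)\dd r .
\]
\end{nota}

Note that $\Theta(f_\delta)=\cN_\delta$. Suppose that $\hat\phi(r):=f(\sqrt{1/4+r^2})$ is entire, and is $O((1+|r|)^{-4})$ on horizontal strips, where $\hat\phi(r)=\int\phi(y)e^{-iry}\dd y$. The Selberg trace formula \cite[Theorem 9.5.3]{Buser} then reads
\begin{equation}\label{eq:selberg}
\Theta(f)=\sum_\gamma\sum_{m\geq1}\frac{\ell(\gamma)\,\phi(m\ell(\gamma))}{\sinh(m\ell(\gamma)/2)} .
\end{equation}

Let $\sinc t=\sin t/t$. For $t\geq0$, take $\hat\phi(r)=\sinc^4(\kappa r/(4+4t))$. This function is non-negative on $\R\cup i\R$, and $\phi$ is supported in $[-\kappa,\kappa]$. On $\TF$, the right-hand side of \eqref{eq:selberg} then vanishes, which gives $\#\{j:\sqrt{\lambda_j}\leq t\}\leq Cg(1+t)^2$. Consequently, for any $f$,
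\begin{equation}\label{eq:apriori}
|\Theta(f)|\leq Cg\,\|f\|_*\qquad\text{on }\TF .
\end{equation}

For integers $L\geq1/\delta$, we approximate $f_\delta$ by
\[
f_{\delta,L}=f_\delta*\psi_L,\qquad\psi_L(t)=\frac{\sin(Lt/2)}{\pi t}\,\sinc^L(t/4).
\]

\begin{lem}\label{lem:test}
The functions $f_{\delta,L}$ have the following properties.
\begin{enumerate}
\item For all $m$, $\|f_\delta-f_{\delta,L}\|_*\leq C_m(L\delta)^{-m}$.
\item On $\TF$, $\Theta(f_{\delta,L})=\sum_\gamma u_{\delta,L}(\ell(\gamma))$, where $u_{\delta,L}$ vanishes outside $(\kappa,L]$ and $|u_{\delta,L}|\leq C$.
\item There is $\sigma(\delta)>0$ such that, for any $D$ and all $L$ large enough in terms of $\delta$, $\kappa$ and $D$, the function $u_{\delta,L}$ satisfies \eqref{eq:hypu} with $\theta=e^{-\sigma(\delta)L}$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\hat\psi_L$ is the convolution of $\one_{[-L/2,L/2]}$ with a probability density supported in $[-L/4,L/4]$. It takes values in $[0,1]$ and equals $1$ on $[-L/4,L/4]$. Hence
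\[
\|f_\delta-f_{\delta,L}\|_\infty\leq\int_{|\xi|\geq L/4}|\hat f_\delta(\xi)|\dd\xi\leq C_m(L\delta)^{-m}.
\]
Moreover, for each $s>0$ there is $\sigma_s>0$ such that
\begin{equation}\label{eq:tail}
|\psi_L(t)|\leq C_se^{-\sigma_sL}(1+|t|)^{-4}\qquad(t\in\R,\ |t|\geq s).
\end{equation}
Taking $s=1/2$ controls $f_{\delta,L}$ on $[1,\infty)$, and (1) follows.

The function $f_{\delta,L}$ is even and entire, and is bounded by $C_L(1+|t|)^{-4}e^{L|\mathrm{Im}\,t|}$. If $t^2=1/4+r^2$, then
\[
2(\mathrm{Im}\,t)^2=|t^2|-\mathrm{Re}\,t^2\leq|r^2|-\mathrm{Re}\,r^2=2(\mathrm{Im}\,r)^2 .
\]
By the Paley--Wiener theorem, the function $\phi$ associated with $f_{\delta,L}$ is supported in $[-L,L]$. By Fourier inversion,
\begin{equation}\label{eq:phi}
\|\phi\|_\infty\leq C\sup_{t\geq1/2}(1+t)^4|f_{\delta,L}(t)|\leq C .
\end{equation}
We define $u_{\delta,L}(y)=\sum_{m\geq1}y\phi(my)/\sinh(my/2)$ for $y>\kappa$, and $u_{\delta,L}(y)=0$ otherwise. For $y>\kappa$,
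\begin{equation}\label{eq:u}
u_{\delta,L}(y)=2ye^{-y/2}\phi(y)+O\big(ye^{-y}\|\phi\|_\infty\big).
\end{equation}
Together with \eqref{eq:selberg}, this proves (2).

For (3), we use \eqref{eq:phi} and \eqref{eq:tail} with $s=\delta/2$. They show that $\|\phi\|_\infty$ is exponentially small in $L$, at a rate depending only on $\delta$. By \eqref{eq:u}, this gives the first condition in \eqref{eq:hypu}. It also gives
\[
\int_\kappa^Lu_{\delta,L}(y)\,y^{i-1}e^y\dd y=2\int_\R y^ie^{y/2}\phi(y)\dd y+O\big(L^{i+1}\|\phi\|_\infty\big).
\]
The last integral is the $i$-th derivative at $s=1/2$ of $s\mapsto f_{\delta,L}(\sqrt{1/4-s^2})$. On the support of $f_\delta$, we have $1/4\leq|\tau|\leq1/2$, so $|\sinc(\tau/4)|$ is bounded away from $1$. Hence there are universal $\rho,\sigma'>0$ such that $|\psi_L(t-\tau)|\leq Ce^{-\sigma'L}$ for all complex $|t|\leq\rho$. The same bound holds for $f_{\delta,L}(t)$, and Cauchy's estimates conclude the proof.
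\end{proof}

\subsection{Interpolation}

The next lemma is a variant of the optimal interpolation bound of Chen--Garza-Vargas--van Handel \cite[Section 3]{CGvH}. We give a direct proof from the classical inequalities of Chebyshev, Bernstein and Markov \cite[Chapter 5]{BE}.

\begin{lem}\label{lem:interp}
Let $P$ be a real polynomial of degree at most $d$, where $d\geq1$, and let $G\geq12d$. If $|P(1/g)|\leq1$ for all integers $g\geq G$, then $|P^{(s)}|\leq C_s(Gd^2)^s$ on $[0,1/(2Gd)]$ for all $s\geq0$.
\end{lem}

\begin{proof}
Let $S(z)=P(z)(1-Gz)^{7d}$, and let $M$ be the maximum of $|S|$ on $[0,1/G]$. We may assume $M>0$. By Chebyshev's inequality, $|P|\leq14^d\sup_{[0,1/(4G)]}|P|$ on $[0,1/G]$. Hence $|S|\leq(14(2/3)^7)^dM<M$ on $[1/(2G),1/G]$. So $M$ is attained at some $z_0\leq1/(2G)$.

If $z_0=0$, then $M\leq1$. Otherwise, let $g=\lceil1/z_0\rceil$. The interval $[1/g,z_0]$ has length at most $z_0^2$. On this interval, Bernstein's inequality gives
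\[
|S'(z)|\leq\frac{8dM}{\sqrt{z(1/G-z)}}\leq16dM\sqrt{G/z_0}.
\]
Thus $M\leq1+6dM/G$, and $M\leq2$. Markov's inequality now gives $|S^{(s)}|\leq2(128Gd^2)^s$ on $[0,1/G]$. On $[0,1/(2Gd)]$, the $i$-th derivative of $(1-Gz)^{-7d}$ is at most $C_i(Gd)^i$. We conclude by the Leibniz rule.
\end{proof}

Let $Q_{\delta,L}$ be the polynomial of Proposition \ref{prp:poly} for $u=u_{\delta,L}$.

\begin{prp}\label{prp:exp}
For any $K\geq1$, there are numbers $a_s(p,\delta)$ such that, for $g\geq C\delta^{-3-\eta}$,
\[
\Big|\Eg[\one_{\TF}\,\cN_\delta^{\,p}]-\sum_{s<K}\frac{a_s(p,\delta)}{g^s}\Big|\leq C\,\frac{\delta^{-(3+\eta)(K+p)}}{g^K},
\]
where $C=C(K,\kappa,R,p,\eta)$. Moreover, $a_s(p,\delta)$ is the limit of the coefficient of $z^s$ in $Q_{\delta,L}$ along a sequence $L\to\infty$.
\end{prp}

\begin{proof}
Let $\Phi(g)=g^{-p}\Eg[\one_{\TF}\cN_\delta^p]$ and $P_L(z)=z^pQ_{\delta,L}(z)$, which has degree $O(L)$. Let $L_0=\lceil C/\delta\rceil$ with $C$ large, and let $L$ range over the values $2^iL_0$. Set $M=K+p$ and $\epsilon_L=(L_0/L)^{4M+1}$. By \eqref{eq:apriori}, Lemma \ref{lem:test} and Proposition \ref{prp:poly},
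\[
|\Phi(g)|\leq C,\qquad|\Phi(g)-P_L(1/g)|\leq C\epsilon_L\qquad(g\geq L^{1+\eta}).
\]

Put $\Delta_{L_0}=P_{L_0}$, and $\Delta_L=P_L-P_{L/2}$ for $L>L_0$. Then $|\Delta_L(1/g)|\leq C\epsilon_L$ for $g\geq L^{1+\eta}$. Let $B_L=L^{3+\eta}$. By Lemma \ref{lem:interp},
\begin{equation}\label{eq:deriv}
|\Delta_L^{(s)}|\leq C\epsilon_LB_L^s\quad\text{on }[0,1/B_L],\qquad 0\leq s\leq M.
\end{equation}
Let $T_L$ be the Taylor polynomial of $\Delta_L$ at $0$ of degree $M-1$. Since $\sum_L\epsilon_LB_L^M\leq CB_{L_0}^M$, the series $T=\sum_LT_L$ converges coefficientwise.

Given $g\geq B_{L_0}$, let $L_*$ be the largest $L$ with $B_L\leq g$. Then
\[
\Phi(g)-T(\tfrac1g)=\big(\Phi(g)-P_{L_*}(\tfrac1g)\big)+\sum_{L\leq L_*}(\Delta_L-T_L)(\tfrac1g)-\sum_{L>L_*}T_L(\tfrac1g).
\]
By \eqref{eq:deriv}, the term of index $L$ in either sum is at most $C\epsilon_L(B_L/g)^M$. For the first sum this is Taylor's formula, and for the second we use $B_L>g$. The first bracket obeys the same bound with $L=L_*$, because $g<B_{2L_*}$. Hence $|\Phi(g)-T(1/g)|\leq C(B_{L_0}/g)^M$. The polynomial $T$ is divisible by $z^p$, and we conclude by multiplying by $g^p$.
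\end{proof}

\section{Proof of the main result}\label{sec:proof}

Theorem \ref{thm:main} will follow from a stronger estimate on tangle-free surfaces.

\begin{prp}\label{prp:TF}
Let $K\geq1$, $\kappa,\eta\in(0,1)$ and $R=R(K,\kappa)$. There is $C$ such that, for all $0<\delta\leq1/12$ and $g\geq C\delta^{-3-\eta}$,
\[
\Eg[\one_{\TF}\,\cN_\delta]\leq C\,\delta^{-(3+\eta)(K+1)}\,g^{-K}.
\]
\end{prp}

\begin{proof}
By Proposition \ref{prp:exp} with $p=1$, it is enough to show that $a_s(1,\delta)=0$ for all $s<K$ and each $\delta$. This claim is qualitative, so we fix $\delta$ and no longer track the dependency on it.

Choose an integer $p>C_0/\sigma(\delta/2)$, with $C_0$ from Proposition \ref{prp:coeff} and $\sigma$ from Lemma \ref{lem:test}. For this $p$ and large $L$, the first $K$ coefficients of $Q_{\delta/2,L}$ are bounded by
\[
C_pL^{C_p}e^{(C_0-p\sigma(\delta/2))L}+e^{-L},
\]
which tends to zero as $L\to\infty$. By Proposition \ref{prp:exp}, $a_s(p,\delta/2)=0$ for $s<K$. Hence $\Eg[\one_{\TF}\cN_{\delta/2}^{\,p}]=O(g^{-K})$ as $g\to\infty$.

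Now $f_{\delta/2}=1$ on the support of $f_\delta$. So, whenever $\cN_\delta>0$, we have $\cN_{\delta/2}\geq\max(1,\cN_\delta)$. It follows that $0\leq\cN_\delta\leq\cN_{\delta/2}^{\,p}$, and that $\Eg[\one_{\TF}\cN_\delta]=O(g^{-K})$. This forces $a_s(1,\delta)=0$ for $s<K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $\epsilon<1/3$. Fix $K\geq1/\epsilon$ and a small $\kappa>0$. Let $R=R(K,\kappa)$, $\eta=\epsilon$ and $\delta=g^{-1/3+\epsilon}$, so that $\delta^{-3-\eta}\leq g^{1-2\epsilon}$.

If $1/9\leq\lambda_1\leq1/4-\delta$, then $1/3\leq\sqrt{\lambda_1}\leq1/2-\delta$, and $\cN_\delta\geq1$. For large $g$, Proposition \ref{prp:TF} therefore gives
\[
\Pg\Big(\lambda_1<\frac14-\delta\Big)\leq\Pg\Big(\lambda_1<\frac19\Big)+\Pg(X\notin\TF)+Cg^{1-2\epsilon(K+1)}.
\]
The first term tends to zero, since $\lambda_1\geq3/16-\epsilon'$ with probability tending to one for every $\epsilon'>0$ \cite{WX,LW}. The last term tends to zero by the choice of $K$. By Lemma \ref{lem:probTF}, the upper limit of the left-hand side is $O(\kappa^2)$ with a universal constant. We conclude by letting $\kappa\to0$.
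\end{proof}

\appendix

\section{Multi-curves leaving no large component}

We bound here the probability of the event discarded in Section \ref{sec:poly}. Estimates of the same kind appear in \cite{Mir13,AM1,HMT}.

\begin{lem}\label{lem:rare}
Let $n_0\geq1$, $\Lambda>0$ and $1\leq N\leq g-1$. Consider the multi-curves with at most $n_0$ components and length at most $\Lambda$, whose complement has no component with $\chi\geq2g-2-N$. The probability that $X$ carries one is at most $g^{Cn_0}e^{2\Lambda}(N/g)^N$, with $C$ universal.
\end{lem}

\begin{proof}
The topological type of a multi-curve with $s\leq3g-3$ components is determined by its dual graph and the genera of the pieces. There are at most $g^{Cs}$ types.

Fix one, with pieces of absolute Euler characteristics $m_i$, so that $\sum m_i=2g-2$. By Mirzakhani's integration formula and \eqref{eq:volbounds}, the expected number of multi-curves of this type with length at most $\Lambda$ is at most
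\[
C^{s}g^2e^{2\Lambda}\,\frac{\prod_im_i!}{(2g-2)!}.
\]
Moving one unit from any other $m_i$ to the largest one increases the product of factorials. We do so until the largest equals $2g-2-N$, and obtain $\prod m_i!\leq N!\,(2g-2-N)!$. The lemma follows from $\binom{2g-2}{N}\geq(g/N)^N$.
\end{proof}

\section{Dependency of the volume expansion on its order}\label{app:vol}

In this appendix we prove Proposition \ref{prp:vol}. The existence of the expansion is due to Mirzakhani--Zograf \cite{MZ}, and the form of its terms to Anantharaman--Monk \cite{AM22}. The dependency on the order is studied in \cite{HMT}, and in \cite{Gui} for a fixed number of boundary components. We use the recursions of \cite{MZ}, but we divide all quantities by the same volume $V_g$. The recursions then become one linear system, up to small errors, which can be treated by a single induction.

\subsection{The recursions}

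For $d\in\mathbb{Z}_{\geq0}^n$, define $[\tau_d]_{h}$ by
\begin{equation}\label{eq:tau}
V_{h,n}(\x)=\sum_d[\tau_d]_h\prod_{i=1}^n\frac{(x_i/2)^{2d_i}}{(2d_i+1)!}.
\end{equation}
These numbers are symmetric in $d$ and satisfy $0\leq[\tau_d]_h\leq V_{h,n}$. They vanish when $|d|>3h-3+n$. We set them to zero if an index is negative or $2h-2+n\leq0$.

We use the following identities for $h\geq3$; see \cite[Section 3]{Mir13} and \cite[Section 2]{MZ}. Let $\alpha_0=1/2$, and let $\alpha_l$, for $l\geq1$, be the successive differences of the sequence $(1-2^{1-2l})\zeta(2l)$. Then $|\alpha_l|\leq C4^{-l}$. Let $E=\{2,\dots,n\}$, and write $d_I$ for the restriction of $d$ to $I$. Subtracting Mirzakhani's recursion for $d+e_1$ from the one for $d$ gives
\begin{multline}\label{eq:R1}
[\tau_d]_h-[\tau_{d+e_1}]_h=\sum_{l\geq0}\alpha_l\Big(8\sum_{i\in E}(2d_i+1)[\tau_{d_1+d_i+l-1}\tau_{d_{E\setminus\{i\}}}]_h\\
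+16\sum_{s+s'=d_1+l-2}\Big([\tau_s\tau_{s'}\tau_{d_E}]_{h-1}+\sum_{\substack{h_1+h_2=h\\ I\sqcup I'=E}}[\tau_s\tau_{d_I}]_{h_1}[\tau_{s'}\tau_{d_{I'}}]_{h_2}\Big)\Big).
\end{multline}
Let $\beta_l=(-1)^{l-1}l\pi^{2l-2}/(2(2l+1)!)$, so that $\sum_{l\geq1}\beta_l=1/(4\pi^2)$. Then
\begin{align}
(2h-2+n)V_{h,n}&=\sum_{l\geq1}\beta_l\,[\tau_l\tau_0^n]_h,\label{eq:R2}\\
[\tau_0\tau_1]_h&=V_{h-1,4}+6\sum_{h_1+h_2=h}V_{h_1,2}V_{h_2,2}.\label{eq:R3}
\end{align}

\begin{nota}
Let $z=1/(8\pi^2g)$. An \emph{index} is a pair $a=(j,d)$ with $j\geq0$, $d\in\mathbb{Z}_{\geq0}^n$ and $n\geq0$. We set
\[
W(a)=z^{n-2j}\,\frac{[\tau_d]_{g-j}}{V_g},\qquad\nu(a)=j+n,\qquad|a|=2\nu(a)+|d|,
\]
and $\rho_q(a)=2^{|a|}(|a|+4q)^q$. In particular, $W(0,\emptyset)=1$.
\end{nota}

Since $\omega_{m+1}=4\pi^2(m-\frac12)\omega_m$, the bounds \eqref{eq:volbounds} give
\begin{equation}\label{eq:shift}
z^t\,\omega_{2g-2+t}\leq C\,2^{|t|/2}\,V_g\qquad(t\in\mathbb{Z},\ |t|\leq g/10).
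\end{equation}
We shall also use that, for $q\geq1$ and $\bar m\geq4q+4$,
\begin{equation}\label{eq:split}
\sum_{\substack{m_1+m_2=\bar m\\ m_1,m_2\geq q}}\omega_{m_1}\omega_{m_2}\leq Cq\,\omega_q\,\omega_{\bar m-q}.
\end{equation}
Indeed, the terms decrease towards the middle, and the second is at most $Cq/\bar m$ times the first.

\subsection{The remainder}

\begin{thm}\label{thm:W}
There are universal constants $A,C_1$ and numbers $w_r(a)$ such that, for all $a$, all $q\geq0$ and all $g\geq\max(2,A(\nu(a)+10q))$,
\[
\Big|W(a)-\sum_{r<q}w_r(a)z^r\Big|\leq C_1(Az)^q\rho_q(a).
\]
\end{thm}

\begin{proof}
For $q=0$ and $A\geq20$, this follows from \eqref{eq:volbounds} and \eqref{eq:shift}, and this fixes $C_1\geq1$. Let $q\geq1$, and assume the result at all lower orders. Letting $g\to\infty$ shows that $|w_r(b)|\leq C_1A^r\rho_r(b)$ for $r\leq q-2$. This ensures the convergence of the series of coefficients below.

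Fix $a$, and let $g\geq A(\nu(a)+10q)$. In what follows, $a'$ is an index with $\nu(a')\leq\nu(a)+5$. The constants $C$ are universal and independent of $A$, provided $A$ is large enough. We say that a quantity is \emph{expandable at $a'$} if it is a polynomial in $z$ of degree less than $q$, with coefficients independent of $g$, plus an error at most $CA^{q-1}z^q\rho_q(a')$.

\emph{Step 1: a criterion.} Consider a sum
\[
\sum_{m=1}^qz^m\sum_{l\geq0}\sum_bt_{m,l}(b)\,W(b),\qquad\sum_b|t_{m,l}(b)|\leq(1+l)4^{-l}\big(C(|a'|+m)\big)^m .
\]
Assume that its coefficients do not depend on $g$, and that $t_{m,l}(b)=0$ unless $\nu(b)\leq\nu(a')+2m$ and $|b|\leq|a'|+4m+l$. We claim that it is expandable at $a'$.

Since $\nu(b)+10(q-m)\leq\nu(a)+10q$, we may expand $W(b)$ at order $q-m$. We have
\[
\rho_{q-m}(b)\leq2^{|a'|+4m+l}\,e^{l/4}\,(|a'|+4q)^{q-m}.
\]
The total error is therefore at most
\[
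C_1z^q\rho_q(a')\sum_{l\geq0}(1+l)\Big(\frac{e^{1/4}}2\Big)^l\sum_{m=1}^q(16C)^mA^{q-m},
\]
which proves the claim for $A\geq32C$.

\emph{Step 2: the difference $W(j,d)-W(j,d+e_1)$ is expandable at $a'=(j,d)$.} Multiply \eqref{eq:R1}, with $h=g-j$, by $z^{n-2j}/V_g$. The non-splitting terms become multiples of $zW(b)$, and satisfy the criterion with $m=1$.

In a splitting term, the two factors have absolute Euler characteristics $m_1=2h_1-1+|I|$ and $m_2=2h-3+n-m_1$. They cannot both be less than $q$. Suppose that $m_1<q$, and let $m=m_1+1$. The term is then
\[
z^m\,[\tau_s\tau_{d_I}]_{h_1}\,W\big(j+h_1,(s',d_{I'})\big).
\]
It vanishes unless $s\leq2m$, and $[\tau_s\tau_{d_I}]_{h_1}\leq C^mm!$. For given $m$, there are at most $\binom{n+m}{m}\leq(n+m)^m/m!$ choices of $(I,h_1)$. These terms thus satisfy the criterion. The case $m_2<q$ is symmetric.

For the terms with $m_1,m_2\geq q$, we use \eqref{eq:split}, and \eqref{eq:shift} with $t=n-2j-q-1$. Their sum is at most
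\[
C(1+d_1)\,2^n\,q\,\omega_q\,z^{q+1}\,2^{\nu(a')+q}\leq2^{|a'|}(Cqz)^{q+1}\leq CA^{q-1}z^q\rho_q(a').
\]

\emph{Step 3: the difference $W(j,0^{n+1})-W(j,0^n)$ is expandable at $a'=(j,0^n)$, if $\nu(a')\leq\nu(a)+4$.} By \eqref{eq:R2} and $8\pi^2gz=1$, this difference equals
\[
4\pi^2(n-2j-2)\,z\,W(j,0^n)+4\pi^2\sum_{l\geq1}\beta_l\big(W(j,0^{n+1})-W(j,(l,0^n))\big).
\]
The first term satisfies the criterion. The $l$-th bracket is a sum of $l$ differences treated in Step 2, at indices where $\rho_q\leq C(2e^{1/4})^l\rho_q(a')$. Since $\beta_l$ decays faster than any exponential, the errors are summable.

\emph{Step 4: the difference $W(j,(0,1))-W(j+1,0^4)$ is expandable at $a'=(j,(0,1))$.} By \eqref{eq:R3}, it equals $6\sum_{h_1}z^{2h_1}V_{h_1,2}W(j+h_1,0^2)$. The terms with $2h_1\leq q$ satisfy the criterion with $m=2h_1$, and those with $2h_2\leq q$ are symmetric. By \eqref{eq:split} and \eqref{eq:shift}, the others add up to at most $2^{|a'|}(Cqz)^{q+1}$, as in Step 2.

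\emph{Step 5: conclusion.} We join $a=(j,d)$ to $(0,\emptyset)$ by the moves of Steps 2 to 4. First lower the entries of $d$ one unit at a time to reach $(j,0^n)$, and then move to $(j,0^4)$. Next, repeat
\[
(i,0^4)\to(i-1,(0,1))\to(i-1,0^2)\to(i-1,0^3)\to(i-1,0^4)
\]
until $(0,0^4)$ is reached. Finally, move to $(0,\emptyset)$.

Along this path, $\nu(a')\leq\nu(a)+4$ and $|a'|\leq|a|+8$, and each value of $|a'|$ occurs a bounded number of times. Hence $\sum\rho_q(a')\leq C\rho_q(a)$, and $W(a)$ is expandable at $a$. For $A\geq C$, this is the required bound. The coefficients agree with those found at lower orders, by uniqueness of asymptotic expansions.
\end{proof}

\subsection{The coefficients}

We say that a sequence has \emph{class $D$} if it agrees on $[D,\infty)$ with a polynomial of degree at most $D$. These sequences form a finite-dimensional space, which is therefore closed under pointwise limits. The next lemma follows the idea of \cite{AM22}.

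\begin{lem}\label{lem:class}
For each $r$ there is $D$ such that, for all $j$ and $n$, the function $w_r(j,d)$ has class $D$ in each variable $d_i$.
\end{lem}

\begin{proof}
We have $w_0=1$. Suppose that $D$ works at all orders less than $r$. Step 2 above, with $q=r+1$, expresses $w_r(j,d)-w_r(j,d+e_1)$ as a convergent linear combination of sequences in $d_1$ of two kinds.

The first kind is a coefficient of lower order, with one argument equal to $d_1+t$, where $t\geq-2r-2$. It has class $D+2r+2$.

The second kind is $\sum_{s+s'=d_1+l-2}w_{r-1}(j+1,(s,s',d_E))$. As a function of $(s,s')$, the summand is a finite sum of products of sequences of class $D$. The generating function of such a sequence is a polynomial of degree at most $2D$ divided by $(1-x)^{D+1}$. Multiplying two of these shows that the sum has class $2D+2$ in $d_1$.

Hence $w_r$ has class $2D+2r+3$ in $d_1$, and in every variable by symmetry.
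\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:vol}]
Let $j=(k+n)/2$, so that $[\tau_d]_h/V_g=z^kW(j,d)$ and $\nu=(k+3n)/2$. We define
\[
v_r(\x)=(8\pi^2)^{-k-r}\sum_dw_r(j,d)\prod_{i=1}^n\frac{(x_i/2)^{2d_i}}{(2d_i+1)!}.
\]
We have $\rho_q(j,d)\leq4^\nu(2\nu+4q)^q\,4^{|d|}$, and $\sum_{i\geq0}x^{2i}/(2i+1)!\leq e^x$. Inserting Theorem \ref{thm:W} in \eqref{eq:tau} gives the first bound in (1). The bound on $v_q$ follows by letting $g\to\infty$.

For (2), we sum over $d_2,\dots,d_n$ first. By Lemma \ref{lem:class}, this leaves a sequence of class $D$ in $d_1$. For a polynomial $P$ of degree at most $D$,
\[
\sum_{i\geq0}P(i)\frac{(x/2)^{2i+1}}{(2i+1)!}=P\Big(\frac{x\partial_x-1}2\Big)\sinh\Big(\frac x2\Big)\in\cE_D .
\]
Changing the first $D$ terms adds a polynomial of degree at most $2D$. Hence $x_1\mapsto x_1v_r(\x)$ belongs to $\cE_{2D}$.
\end{proof}

\end{document}
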